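# Bolic spaces and the Novikov conjecture: a short proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kasparov and Skandalis proved that the reduced Baum–Connes map is injective, with arbitrary coefficients, for discrete groups acting properly and isometrically on weakly bolic, weakly geodesic spaces of bounded coarse geometry. We give a short proof. It needs no Rips complex, $\gamma$-element or Dirac element, and it uses only the first of the two bolicity axioms.

## 1. Introduction

This note starts from the question of how much geometry is needed in the theorem of G. Kasparov and G. Skandalis [KS2] on "bolic" spaces. Weak bolicity consists of a smoothness condition (B1) and a convexity condition (B2′). It turns out that the second can be dropped, and that the proof then becomes much shorter.

**Theorem 1.1.** *Let a countable discrete group $\Gamma$ act properly by isometries on a weakly geodesic metric space of bounded coarse geometry which satisfies* (B1), *for instance a weakly bolic one. Then the Baum–Connes map*
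$$\beta^B:K^{\rm top}_*(\Gamma;B)\to K_*(B\rtimes_r\Gamma)$$
*is injective for every $\Gamma$-algebra $B$. In particular, $\Gamma$ satisfies Novikov's conjecture on higher signatures.*

This contains Theorems 1.1 and 5.2 of [KS2]. The hypotheses are recalled in Section 2. The last assertion is the usual consequence of the case $B=\mathbf C$ (see [BCH, §7]).

The theorem of [KS2] followed earlier results on manifolds of nonpositive curvature [K2], buildings [KS1] and hyperbolic groups [CM]. Its method was carried over to foliations in [Tu]. Nishikawa [N] showed how to dispense with proper algebras once a suitable cycle for the $\gamma$-element is available. The recent preprint [P] announces property A for CAT(0) groups, which by [H] gives another approach to cocompact actions on proper CAT(0) spaces. For the full statement, the only earlier proof known to us is that of [KS2].

The idea of our proof is the following. Let $Y$ be an invariant net in our space and $H=\ell^2(Y)$. The algebra $\mathcal A$ attached to $H$ in [HKT] and [HK] consists of Clifford-valued functions of $u=(t,v)\in\mathbf R_+\times H$. Its Bott element is Clifford multiplication by $u-w$, for a centre $w\in H$. The action on $H$ is linear, so in general $\mathcal A$ is not proper. However, the *ideal* $\mathcal J$ lying over a neighbourhood $U$ of the unit sphere is proper.

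A Bott operator centred on the sphere is Fredholm over $\mathcal J$, but it need not be invariant modulo $\mathcal J$. We therefore let the centre depend on $u$. We take the measure $|v|^2$ on $Y$, discard its distant part, push the outer layer of the rest towards a base point, normalize, and take the square root. Near infinity in $U$, this centre stays away from $u$, because it is supported in too small a ball. It is also almost equivariant, because by (B1) the direction of the push hardly depends on the base point.

Several ingredients are borrowed, although we include their proofs:

- the invariant measure of Lemma 2.1, the averaging over base points behind Proposition 2.2, and the use of square roots of measures come from [KS2, 3.2 and §6];
- the properness of $U$ is a variant of [KS2, 4.1];
- the topology on $\mathbf R_+\times H$ comes from [HK], and the description of $\mathcal A$ by functions is adapted from [GWY].

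Testing on finite subgroups instead of constructing a Dirac element is also a known device ([H], [CEO], [MN]). What we add is the ideal $\mathcal J$ and the moving centre. Apart from basic $KK$-theory [K2], we quote three general facts, stated in Section 3. None of them involves the geometry of $\Gamma$.

The plan is as follows:

- Section 2 contains all the metric geometry.
- Section 3 gives a criterion for injectivity.
- Sections 4 and 5 construct the moving centre and the dual Dirac element.
- Section 6 verifies the criterion.

All $C^*$-algebras are regarded as trivially graded, and tensor products are minimal. We write $s_+=\max(s,0)$.

## 2. Bolicity and bounded geometry

Our hypotheses on the metric space $(X,d)$ are the following, for some $\delta>0$.

- *Weak geodesicity.* For $x,y\in X$ and $0\le t\le d(x,y)$ there is $z\in X$ with $d(x,z)\le t+\delta$ and $d(z,y)\le d(x,y)-t+\delta$.
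- *Bounded coarse geometry.* For each $R$ there is $K(R)$ such that a closed ball of radius $R$ contains at most $K(R)$ points at mutual distances $\ge\delta$.
- (B1) For each $r$ there is $R$ such that $d(x,y)+d(a,b)\le r$ and $d(x,a)+d(y,b)\ge R$ imply
$$d(x,b)+d(y,a)\le d(x,a)+d(y,b)+2\delta .$$

Each condition persists when $\delta$ increases, so one $\delta$ serves for all three. We rescale the metric so that $\delta=1$.

Properness of the action means that $\{g\in\Gamma: d(x,gx)\le R\}$ is finite for all $x$ and $R$. For proper metric spaces, the setting of [KS2, §3], this is the usual topological notion.

Fix $o\in X$ and put $|x|=d(o,x)$ and $|g|=d(o,go)$. Then $|g^{-1}|=|g|$ and $\big||gx|-|x|\big|\le|g|$.

**Lemma 2.1.** *There are a $\Gamma$-invariant set $Y\subset X$ and a $\Gamma$-invariant measure $\mu$ on $Y$ such that the sets $Y(x,R)=\{a\in Y:d(x,a)\le R\}$ are finite and*
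$$\mu(Y(x,2))\ge1,\qquad \mu(Y(x,R))\le K(R)\qquad(x\in X,\ R>0).$$

*Proof.* Let $Y$ be the union of a maximal family of orbits at mutual distances $\ge1$. For $a\in Y$, the set $N(a)=\{b\in Y:d(a,b)<1\}$ lies in $\Gamma a$, hence is finite. Put $\mu(a)=1/\#N(a)$. This is constant on orbits, so $\mu(N(a))=1$.

By maximality, every $x\in X$ satisfies $d(x,a)<1$ for some $a\in Y$, and then $N(a)\subset Y(x,2)$. A maximal $1$-separated subset of $Y(x,R)$ has at most $K(R)$ points $a$, and the corresponding sets $N(a)$ cover $Y(x,R)$. ∎

Write $Y_R=Y(o,R)$, and let $\operatorname{Prob}(Y)\subset\ell^1(Y)$ be the set of probability measures, with the norm topology. To normalize measures we use the inequality, valid for nonzero vectors of any normed space,
$$\Big\|\frac{m}{\|m\|}-\frac{m'}{\|m'\|}\Big\|\le\frac{2\|m-m'\|}{\|m\|}.\tag{1}$$

**Proposition 2.2.** *For every integer $n\ge1$ there are $R_n>0$ and measures $p_n(a)\in\operatorname{Prob}(Y)$, defined for $a\in Y$ with $|a|\ge R_n$, such that:*

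a) *$p_n(a)$ is supported in $Y_{|a|-n}$;*

b) *$\|p_n(ga)-g\,p_n(a)\|_1\le|g|/n$ whenever both terms are defined.*

*Proof.* Put $L=2nK(n+8)$. For $a,b\in Y$ let
$$D(a,b)=\inf\{\,|y| : y\in X,\ d(y,b)\le d(y,a)-n-2\,\}\in[0,\infty].$$
Define a measure $m_a$, supported in $Y(a,n+8)$, by
$$m_a(b)=\mu(b)\,\big(1-D(a,b)/L\big)_+\qquad(b\in Y(a,n+8)).$$
Choose $R_n\ge n+5$ at least as large as the constant given by (B1) for $r=L+n+8$, and let $|a|\ge R_n$.

Weak geodesicity gives $x\in X$ with $d(a,x)\le n+6$ and $|x|\le|a|-n-4$. Every $b\in Y(x,2)$ satisfies $d(a,b)\le n+8$ and $|b|\le|a|-n-2$, so $D(a,b)=0$. Hence $\|m_a\|_1\ge1$. Set $p_n(a)=m_a/\|m_a\|_1$.

a) If $m_a(b)>0$, there is $y$ with $|y|<L$ and $d(y,b)\le d(y,a)-n-2$. Condition (B1), applied to $o,y,a,b$, gives
$$|b|\le|a|+d(y,b)-d(y,a)+2\le|a|-n.$$

b) The numbers $D(ga,gb)$ and $D(a,b)$ are both infinite or differ by at most $|g|$. Therefore
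$$\|m_{ga}-gm_a\|_1\le K(n+8)\,|g|/L=|g|/2n,$$
and we apply (1). ∎

We make no further use of $X$.

## 3. A criterion for injectivity

Let $K^{\rm top}_*(\Gamma;B)=RK^\Gamma_*(\underline E\Gamma;B)$. The source and target of $\beta^B$ are functorial for elements of $KK^\Gamma$, and $\beta$ is natural. A $\Gamma$-algebra is *proper* if it is a $\Gamma$-$C_0(W)$-algebra for some locally compact proper $\Gamma$-space $W$. From now on we put
$$\nu(s)=s/\max(|s|,1/4)\qquad(s\in\mathbf R).$$

Here are the facts that we quote. The first two hold for all countable groups and separable algebras.

**(I) Proper coefficients** ([GHT, Theorem 13.1]; in $KK$-theory, [CEM]). If $B$ is proper, then $\beta^B$ is an isomorphism.

**(II) Restriction to finite subgroups** ([CEO, Theorem 1.5]; see also [ELPW, Proposition 1.6]). Suppose that $x\in KK_i^\Gamma(B,B')$ induces an isomorphism $K_*(B\rtimes G)\to K_{*+i}(B'\rtimes G)$ for every finite subgroup $G$. Then $x$ induces an isomorphism $K^{\rm top}_*(\Gamma;B)\to K^{\rm top}_{*+i}(\Gamma;B')$. (The case $i=1$ follows from the case $i=0$ by suspending $B'$.)

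**(III) Bott periodicity** ([A], [K1, §5]). Let $V$ be a finite-dimensional unitary representation of a finite group $G$. Let $\varepsilon$ be the parity operator of the complex exterior algebra $\Lambda V$, and put $c(y)=\operatorname{ext}(y)+\operatorname{ext}(y)^*$ for $y\in V$. Then the multiplier $(x,y)\mapsto\nu(x\varepsilon+c(y))$ defines an invertible element of
$$KK^G_1\big(\mathbf C,\ C_0(\mathbf R\times V,\operatorname{End}\Lambda V)\big).$$

**Proposition 3.1.** *Let $\mathcal A$ be a separable $\Gamma$-algebra, $\iota:\mathcal J\to\mathcal A$ the inclusion of an invariant ideal which is a proper $\Gamma$-algebra, and $\eta\in KK_1^\Gamma(\mathbf C,\mathcal J)$. Suppose that, for every finite subgroup $G$ and every separable $G$-algebra $B$, the element $1_B\otimes\operatorname{res}_G\iota_*\eta$ induces an isomorphism*
$$K_*(B\rtimes G)\to K_{*+1}((B\otimes\mathcal A)\rtimes G).$$
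*Then $\beta^B$ is injective for every $\Gamma$-algebra $B$.*

*Proof.* Let $B$ be separable and $\beta^B(z)=0$. By naturality, $\beta^{B\otimes\mathcal J}(z\otimes\eta)=0$. Since $B\otimes\mathcal J$ is proper, (I) gives $z\otimes\eta=0$. Hence $z\otimes\iota_*\eta=0$, and (II) gives $z=0$.

For general $B$, the map $\beta^B$ is the inductive limit of the corresponding maps for the separable invariant subalgebras, so it is injective too. ∎

## 4. The moving centre

### Shrinking a ball

Let $e_a$ denote the unit mass at $a\in Y$.

**Lemma 4.1.** *There are an integer $r_*\ge2$ and a norm-continuous family $(T_r)_{r\ge r_*}$ of positivity-preserving contractions of $\ell^1(Y)$ such that:*

a) *$T_re_a$ has mass $1$ if $|a|\le r$, and is zero if $|a|\ge2r$;*

b) *$T_re_a$ is supported in $Y_{r-3}$ for every $a$;*

c) *for each $g\in\Gamma$, $\|T_{r'}\,g-g\,T_r\|\to0$ as $r,r'\to\infty$ with $|r-r'|$ bounded.*

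*Proof.* Define continuous functions $\varphi,\psi$ on $\mathbf R$ by the following rules, interpolating linearly on the remaining intervals:

- $\varphi=1$ on $(-\infty,-2]$ and $\varphi=0$ on $[-1,\infty)$;
- $\psi=1$ on $[-1,0]$ and $\psi=0$ outside $(-2,1)$.

Both are $1$-Lipschitz, and $\varphi+\psi\le1$, with equality on $(-\infty,0]$.

For $n\ge3$ and $r\ge R_{2n}+2n$, put
$$T_{n,r}\,e_a=\varphi(\tau)\,e_a+\psi(\tau)\,p_{2n}(a),\qquad\tau=(|a|-r)/n.$$
The first term occurs only if $|a|<r-n$. The second occurs only if $r-2n<|a|<r+n$, and then $p_{2n}(a)$ is defined and supported in $Y_{r-n}$. So $T_{n,r}$ is a positivity-preserving contraction satisfying a) and b).

Replacing $(a,r)$ by $(ga,r')$ changes $\tau$ by at most $(|g|+|r-r'|)/n$. Together with Proposition 2.2.b), this gives
$$\|T_{n,r'}\,g-g\,T_{n,r}\|\le3\big(|g|+|r-r'|\big)/n.\tag{2}$$

It remains to let $n$ grow slowly with $r$. Choose integers $r_*=r_3<r_4<\cdots$ with $r_{n+1}\ge r_n+n$, such that $T_{n,r}$ and $T_{n+1,r}$ are both defined for $r\ge r_n$. For $r=(1-s)r_n+sr_{n+1}$ with $0\le s\le1$, set
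$$T_r=(1-s)\,T_{n,r}+s\,T_{n+1,r}.$$
Properties a) and b) are preserved. By (2), on $[r_n,\infty)$ the map $r\mapsto T_r$ is $5/n$-Lipschitz and $\|T_rg-gT_r\|\le3|g|/n$. This proves c). ∎

### A neighbourhood of the unit sphere

Let $H=\ell^2(Y)$, with complex scalars. Consider the half-space $Z=\mathbf R_+\times H$ in the real Hilbert space $\mathbf R\oplus H$. We write its points as $u=(t,v)$, identify $H$ with $\{0\}\times H$, and let $\Gamma$ act on $v$.

Give $Z$ the weakest topology for which all the functions $u\mapsto\|u-w\|$, $w\in H$, are continuous. The map $u\mapsto(\|u\|,v)$ identifies $Z$ with the closed subset $\{(\rho,v):\|v\|\le\rho\}$ of $\mathbf R\times H_{\rm weak}$. Thus $Z$ is locally compact and second countable, its closed bounded subsets are compact, and the coordinates $v(a)$ are continuous.

For an integer $j\ge r_*$, let $S_j$ be the unit sphere of the finite-dimensional space $\ell^2(Y_j)$. The distance from $u$ to $S_j$ is
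$$d_j(u)=\big(\|u\|^2+1-2\|v|_{Y_j}\|\big)^{1/2},$$
which is continuous on $Z$. With the convention $1/0=\infty$, put
$$r(u)=\min_{j\ge r_*}\Big(j+\frac1{(1-2d_j(u))_+}\Big),\qquad U=\{u\in Z:r(u)<\infty\}.$$
So $U$ is the union of the open balls of radius $1/2$ in $Z$ centred at the finitely supported unit vectors of $H$.

**Lemma 4.2.**

a) *The function $r:U\to[r_*,\infty)$ is continuous and proper.*

b) *$U$ is a proper $\Gamma$-space, and $|r(gu)-r(u)|\le|g|+1$ on $U$.*

c) *For $u=(t,v)\in U$, the measure $|v|^2$ gives mass at least $1/4$ to $Y_{r(u)}$.*

d) *If $u\in U$, $r(u)\ge r_*+3$ and $w$ is a unit vector supported in $Y_{r(u)-3}$, then $\|u-w\|>1/4$.*

*Proof.* a) For each $C$, the function $\min(r,C)$ is a minimum of finitely many continuous functions on $Z$. So $r:Z\to[r_*,\infty]$ is continuous. The set $\{r\le C\}$ is closed in $Z$ and bounded, hence compact.

b) The inclusions $gS_j\subset S_{j+\lceil|g|\rceil}$ give the invariance of $U$ and the inequality. If the open balls of radius $1/2$ around unit vectors $gw$ and $w'$ meet, then $\|gw-w'\|<1$, so the supports of $gw$ and $w'$ meet. For finitely supported $w,w'$, this happens for only finitely many $g$. A compact subset of $U$ is covered by finitely many such balls, so the action is proper.

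c) If $j$ realizes the minimum, then $j\le r(u)$ and $d_j(u)<1/2$. Hence $\|v|_{Y_j}\|>1/2$.

d) We have $w\in S_j$ for $j=\lceil r(u)-3\rceil$. If $\|u-w\|\le1/4$, then $r(u)\le j+2<r(u)$, a contradiction. ∎

By a), a point $u$ tends to infinity in $U$ exactly when $r(u)\to\infty$.

**Definition 4.3.** Let $G$ be a subgroup of $\Gamma$. A continuous map $q:U\to\operatorname{Prob}(Y)$ is *$G$-admissible* if:

(A1) $q(u)$ is supported in $Y_{r(u)-3}$ whenever $r(u)$ is large enough;

(A2) for every $g\in G$, $\|q(gu)-g\,q(u)\|_1\to0$ as $r(u)\to\infty$.

The $G$-admissible maps form a convex set.

**Proposition 4.4.** *There exists a $\Gamma$-admissible map.*

*Proof.* For $u=(t,v)\in U$ put
$$m(u)=T_{r(u)}\big(|v|^2\big),\qquad q(u)=m(u)/\|m(u)\|_1 .$$
By Lemmas 4.1.a) and 4.2.c), $\|m(u)\|_1\ge1/4$. On the open set $\{r<C\}$ we have
$$m(u)=\sum_{a\in Y_{2C}}|v(a)|^2\,T_{r(u)}e_a,$$
a finite sum of continuous functions. So $q$ is continuous. Condition (A1) follows from Lemma 4.1.b).

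Finally, since $\|v\|\le3/2$,
$$\|m(gu)-g\,m(u)\|_1\le\tfrac94\,\|T_{r(gu)}\,g-g\,T_{r(u)}\|.$$
This tends to $0$ as $r(u)\to\infty$, by Lemmas 4.2.b) and 4.1.c). Now (1) gives (A2). ∎

## 5. The dual Dirac element

### The algebras $\mathcal A$ and $\mathcal J$

Let $\mathrm{Cl}$ be the complex Clifford $C^*$-algebra of the real Hilbert space $\mathbf R\oplus H$. It is generated by self-adjoint elements $c(e)$, real-linear in $e$, with $c(e)^2=\|e\|^2$. For a subspace $V\subset H$, let $\mathrm{Cl}(V)$ be the unital $C^*$-subalgebra generated by $c(V)$. The group $\Gamma$ acts on $\mathrm{Cl}$ by $g\,c(e)=c(ge)$, and on bounded functions $\Phi:Z\to\mathrm{Cl}$ by $(g\Phi)(u)=g(\Phi(g^{-1}u))$.

**Definition 5.1.** Let $\mathcal A$ be the $C^*$-algebra of bounded functions $Z\to\mathrm{Cl}$ generated by
$$u\mapsto f(c(u))\,\omega,\qquad f\in C_0(\mathbf R),\quad\omega\in\mathrm{Cl}(H).$$

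This is a separable $\Gamma$-algebra, and its elements tend to $0$ as $\|u\|\to\infty$. It contains the scalar functions $e^{-\|u\|^2}$ and
$$e^{-\|u\|^2}\big(c(u)c(w)+c(w)c(u)\big)=2e^{-\|u\|^2}\operatorname{Re}\langle v,w\rangle\qquad(w\in H).\tag{3}$$
These belong to $C_0(Z)$ and separate points, and the first vanishes nowhere. By the Stone–Weierstrass theorem, $C_0(Z)\subset\mathcal A$. Writing $\xi=(\xi e^{\|u\|^2})e^{-\|u\|^2}$, we deduce that
$$\xi\,c(u)\in\mathcal A\quad\text{and}\quad\xi\,c(w)\in\mathcal A\qquad(\xi\in C_c(Z),\ w\in H).\tag{4}$$

Let $\mathcal J$ be the closure of $C_c(U)\mathcal A$. It is an invariant ideal of $\mathcal A$ and a $\Gamma$-$C_0(U)$-algebra. By Lemma 4.2.b), it is a proper $\Gamma$-algebra.

We regard the elements of $\mathcal J$ as functions on $U$. Call a bounded function $\Phi:U\to\mathrm{Cl}$ *locally in $\mathcal A$* if $\xi\Phi$, extended by zero, belongs to $\mathcal A$ for all $\xi\in C_c(U)$. Such a function is a multiplier of $\mathcal J$. If moreover $\|\Phi(u)\|\to0$ as $r(u)\to\infty$, then $\Phi\in\mathcal J$, since $\Phi$ is a uniform limit of functions $\xi^2\Phi$.

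### The operators $\Phi_q$

For a continuous map $q:U\to\operatorname{Prob}(Y)$, the pointwise square root $\sqrt{q(u)}$ is a unit vector of $H$. Put
$$\Phi_q(u)=\nu\Big(c\big(u-\sqrt{q(u)}\big)\Big)=\frac{c\big(u-\sqrt{q(u)}\big)}{\max\big(\|u-\sqrt{q(u)}\|,\ 1/4\big)}.$$
We have $\|\sqrt p-\sqrt{p'}\|_2^2\le\|p-p'\|_1$ for probability measures $p,p'$. The map $e\mapsto e/\max(\|e\|,1/4)$ is $4$-Lipschitz, being $4$ times the projection onto a ball. Hence
$$\|\Phi_q(u)-\Phi_{q'}(u)\|\le4\,\|q(u)-q'(u)\|_1^{1/2}.\tag{5}$$

**Proposition 5.2.** *If $q$ is $G$-admissible, then $(\mathcal J,\Phi_q)$ is a cycle for $KK_1^G(\mathbf C,\mathcal J)$. Its class does not depend on the choice of the $G$-admissible map $q$.*

*Proof.* The map $\sqrt q:U\to H$ is norm-continuous, so $u\mapsto\|u-\sqrt{q(u)}\|$ is continuous. On a compact set, $\sqrt q$ is a uniform limit of finite sums $\sum\xi_iw_i$ with $\xi_i\in C_c(U)$ and $w_i\in H$. By (4), $\Phi_q$ is locally in $\mathcal A$. It is therefore a self-adjoint multiplier of $\mathcal J$.

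By (A1) and Lemma 4.2.d), the scalar function
$$1-\Phi_q(u)^2=\big(1-16\,\|u-\sqrt{q(u)}\|^2\big)_+$$
vanishes for large $r(u)$. So it belongs to $C_c(U)\subset\mathcal J$.

For $g\in G$ we have $g\Phi_q=\Phi_{q'}$, where $q'(u)=g\,q(g^{-1}u)$. By (A2) and (5), $g\Phi_q-\Phi_q$ tends to $0$ at infinity in $U$, so it belongs to $\mathcal J$. Thus $(\mathcal J,\Phi_q)$ is a cycle.

By (5) again, the segment joining two $G$-admissible maps gives a norm-continuous path of cycles. ∎

By Propositions 4.4 and 5.2, we obtain the *dual Dirac element*
$$\eta=[\mathcal J,\Phi_q]\in KK_1^\Gamma(\mathbf C,\mathcal J),$$
where $q$ is any $\Gamma$-admissible map.

## 6. Conclusion of the proof

Fix a finite subgroup $G\subset\Gamma$. Let $p$ be the uniform probability measure on a $G$-orbit in $Y$, and put $w=\sqrt p$. By (4), the function
$$\Psi(u)=\nu(c(u-w))\qquad(u\in Z)$$
is a multiplier of $\mathcal A$. It is self-adjoint and $G$-invariant. The scalar function $1-\Psi^2$ is supported in the compact ball $\{\|u-w\|\le1/4\}\subset U$, so it belongs to $\mathcal J$. Let
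$$\lambda=[\mathcal A,\Psi]\in KK_1^G(\mathbf C,\mathcal A).$$

**Lemma 6.1.** *We have $\operatorname{res}_G\iota_*\eta=\lambda$.*

*Proof.* The constant map with value $p$ is $G$-admissible, and so is every $\Gamma$-admissible map. By Proposition 5.2, $\operatorname{res}_G\eta=[\mathcal J,\Psi]$. Its image under $\iota_*$ is given by the same pair, with $\mathcal J$ viewed as a Hilbert $\mathcal A$-module.

Since $1-\Psi^2\in\mathcal J$, the operator $\Psi$ on the module $\{f\in C([0,1],\mathcal A):f(0)\in\mathcal J\}$ is a homotopy from this pair to $(\mathcal A,\Psi)$. ∎

The next lemma is the Bott periodicity theorem of [HKT] in the easy case of a finite group.

**Lemma 6.2.** *For every separable $G$-algebra $B$, the element $1_B\otimes\lambda$ induces an isomorphism $K_*(B\rtimes G)\to K_{*+1}((B\otimes\mathcal A)\rtimes G)$.*

*Proof.* Let $V$ run over the spaces $\ell^2(F)$, where $F\subset Y$ is finite, $G$-invariant and contains the support of $w$. Let $\mathcal A_V\subset\mathcal A$ be generated by the functions $f(c(u))\omega$ with $\omega\in\mathrm{Cl}(V)$. These $G$-algebras increase with $V$ and have dense union. Each contains the approximate unit $(e^{-\|u\|^2/n})_n$ of $\mathcal A$.

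We first identify $\mathcal A_V$. The operators in (III) identify $\mathrm{Cl}(V)$ equivariantly with $\operatorname{End}\Lambda V$. The parity operator $\varepsilon$ is then an even, $G$-invariant element of $\mathrm{Cl}(V)$ which anticommutes with $c(V)$.

Write $u=u'+u_V$, with $u_V\in V$ and $u'\perp V$. The element $\varepsilon c(u')$ is self-adjoint, has square $\|u'\|^2$, and commutes with $\mathrm{Cl}(V)$. So there is an equivariant $*$-homomorphism $\pi$, defined on
$$C_0(\mathbf R\times V,\operatorname{End}\Lambda V)=C_0(\mathbf R)\otimes C_0(V,\mathrm{Cl}(V))$$
by
$$\pi(f\otimes h)(u)=f(\varepsilon c(u'))\,h(u_V).$$
In other words, $\pi$ substitutes $\varepsilon c(u')$ for $x\in\mathbf R$ and $u_V$ for $y\in V$. This substitution turns $x\varepsilon+c(y)$ into $c(u)$.

The map $\pi$ is injective. Indeed, let $u=(t,y)$ with $t>0$ and $y\in V$. Since $\varepsilon c(u')$ is odd, both $t$ and $-t$ lie in its spectrum. Its spectral projections commute with the simple algebra $\mathrm{Cl}(V)$. Hence $\pi(\Phi)(u)=0$ forces $\Phi(\pm t,y)=0$.

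The image of $\pi$ is $\mathcal A_V$. Indeed, $\pi$ maps the functions $f(x\varepsilon+c(y))\omega$ to the generators of $\mathcal A_V$, so it suffices to see that these functions generate the domain. Put $E=e^{-x^2-\|y\|^2}$. Taking anticommutators with $\varepsilon$ and $c(V)$ as in (3), we find that the algebra they generate contains $E$, $xE$ and $\operatorname{Re}\langle y,y'\rangle E$ for $y'\in V$. It therefore contains $C_0(\mathbf R\times V)$. As it also contains every $E\omega$, it is the whole domain.

Under $\pi$, the multiplier $\nu(x\varepsilon+c(y-w))$ corresponds to $\Psi$. Translation by $w$ is $G$-equivariant, so by (III) the class
$$\lambda_V=[\mathcal A_V,\Psi]\in KK_1^G(\mathbf C,\mathcal A_V)$$
is invertible. Thus $1_B\otimes\lambda_V$ induces an isomorphism
$$K_*(B\rtimes G)\to K_{*+1}((B\otimes\mathcal A_V)\rtimes G).$$
The inclusions $\mathcal A_V\subset\mathcal A_{V'}\subset\mathcal A$ are nondegenerate, so they carry $\lambda_V$ to $\lambda_{V'}$ and to $\lambda$. The lemma follows by continuity of $K$-theory. ∎

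*Proof of Theorem 1.1.* By Lemmas 6.1 and 6.2, the triple $(\mathcal A,\mathcal J,\eta)$ satisfies the hypotheses of Proposition 3.1. ∎

**Remark 6.3.** Sections 4–6 use only a $\Gamma$-set $Y$ with finite stabilizers, a function $|\cdot|$ on $Y$ with finite sublevel sets and $\big||ga|-|a|\big|\le|g|$, and the conclusion of Proposition 2.2. Such data also exist when $\Gamma$ acts amenably on a compact space. Take $Y=\Gamma$ with a proper length function, and obtain $p_n$ by composing an orbit map with a sufficiently equivariant map into the probability measures on a finite subset of $\Gamma$. Only the finitely many $g$ with $|g|<2n$ impose a condition in 2.2.b). The same argument therefore proves Higson's injectivity theorem [H].
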